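\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Min}{\operatorname{Min}}

\title[Density of Lyapunov instability]{Density of Lyapunov unstable elliptic equilibria in three or more degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $d\ge3$ degrees of freedom, every real-analytic Hamiltonian with an elliptic equilibrium of indefinite type is shown to be a limit, uniformly on a fixed complex polydisc, of Hamiltonians for which the equilibrium is elliptic and Lyapunov unstable. If the Hamiltonian is integrable and isoenergetically non-degenerate, the frequency vector and any finite jet can be kept unchanged. The second statement was known for $d\ge5$. Both fail for $d=2$.
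\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

An elliptic equilibrium of a Hamiltonian with $d$ degrees of freedom is Lyapunov stable in two classical situations. If the quadratic part is definite, the energy confines the orbits. If $d=2$ and a generic twist condition holds, invariant tori confine them \cite{A61}. Arnold conjectured that in all other cases the equilibrium of a generic analytic Hamiltonian is unstable \cite{A94}. The expected cause is the drift along resonances that he found in \cite{A64}.

In the smooth category, Douady \cite{Do} showed that instability can be created by an arbitrarily small perturbation. Kaloshin, Mather and Valdinoci \cite{KMV}, relying on a diffusion theorem announced by Mather, obtained generic instability of convex resonant elliptic points of smooth four-dimensional symplectic maps.

The first analytic examples with non-resonant frequency are due to Fayad \cite{Fa}. They allow any indefinite frequency vector when $d\ge4$ and certain Liouville vectors when $d=3$. The Diophantine case with $d=3$ is left open there. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that, for $d\ge5$, an open and dense set of integrable Hamiltonians with an indefinite equilibrium can be made unstable by small analytic perturbations that preserve the normal form to any given order. They point out that density among all analytic Hamiltonians, for $d\ge5$, would follow from a theorem on local integrability announced by Krikorian.

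We prove two results. Theorem \ref{A} extends the main theorem of \cite{FPSS} to the optimal range $d\ge3$. Theorem \ref{B} shows, for every $d\ge3$ and with no assumption of integrability, convexity or non-degeneracy, that instability is dense among all real-analytic Hamiltonians with an indefinite elliptic equilibrium. Thus the density form of Arnold's conjecture holds unconditionally.

Both results rest on a theorem of generic drift along a resonant cylinder, Theorem \ref{D}. The available theorems of this kind do not apply here. Those of Cheng and Yan \cite{CY} and of Bernard, Kaloshin and Zhang \cite{BKZ} use convexity and non-analytic perturbations. Those of Chen and de la Llave \cite{CL} and of Delshams and Zhang \cite{DZ} concern analytic a priori unstable systems, where the splitting of separatrices is visible at first order. That of Gelfreich and Turaev \cite{GT} assumes a transverse homoclinic cylinder. The two additional degrees of freedom in \cite{FPSS} serve to reach this last situation: one parameter creates transversality while the dynamics on the cylinder is still integrable, and a much smaller one creates drift.

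We allow non-integrable dynamics on the cylinder and do not prove transversality. Instead, we show that generically the splitting potential of \emph{every} invariant torus of the cylinder has a set of minima with bounded components, and that this suffices for drift. The main step is a maximum principle which compares invariant tori of two nearby Hamiltonians.

Several ideas are borrowed. Conserved quantities are used as coupling constants for a sequence of resonant modes in \cite{Fa,FPSS}; in Theorem \ref{A} the energy takes over this role. The use of a resonance through the equilibrium, as in Theorem \ref{B}, is the strategy of \cite{KMV}. Invariant curves appear as the only obstruction to drift in Moeckel's work \cite{Moe} (see also \cite{GM}), and recurrence is used for shadowing in \cite{GT,GLS}. Our condition on minima is modelled on \cite{CY}. Showing that the exceptional parameters of a two-parameter family are controlled by one real number is an idea of \cite{GT}. The approximation of localized perturbations by analytic ones follows \cite{Ze,GT,DZ}.

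We do not prove Arnold's conjecture in the sense of Baire category. Moreover, Theorem \ref{B} moves the frequency to a nearby resonant vector, so density at a fixed non-resonant frequency, around a non-integrable Hamiltonian, is not settled here.

\section{Main statements}

\subsection{Functional setting}
We keep the notation of \cite{FPSS}. Let $\mathcal P^d_\rho$ be the space of real-analytic functions of $z=(q,p)\in\R^{2d}$ with a bounded holomorphic extension to the polydisc of radius $\rho$, and let $\|\cdot\|_\rho$ be the supremum norm on that polydisc. Put $I_j=(q_j^2+p_j^2)/2$. The origin is an \emph{elliptic equilibrium} with frequency $\omega$ if, in linear symplectic coordinates and up to a constant, the Hamiltonian is $\omega\cdot I+O(|z|^3)$ with all $\omega_j\ne0$. We call it, and $\omega$, \emph{indefinite} if the $\omega_j$ take both signs.

Let $\mathcal M^d_\rho(\omega)\subset\mathcal P^d_\rho$ consist of the integrable Hamiltonians
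\begin{equation}\label{f}
F_0=f(I)=\omega\cdot I+\tfrac12Q(I,I)+O(|I|^3).
\end{equation}
Given a coordinate subspace $\R^3\subset\R^d$ on which $\omega$ does not vanish, consider the isoenergetic condition
\begin{equation}\label{H}
Q\text{ is non-degenerate on the plane }\R^3\cap\omega^\perp.\tag{H}
\end{equation}
It is the non-vanishing of a non-zero polynomial in $Q$, hence open and dense.

Generic perturbations will be taken in the separable Banach space $\cE$ of real entire functions $g=\sum g_\alpha z^\alpha$ with $\|g\|=\sum|g_\alpha|\,|\alpha|!<\infty$, or in its subspace $\cE_N$ of functions that are $O(|z|^{N+1})$. Note that $\|g\|_\rho\le e^\rho\|g\|$.

\subsection{Lyapunov instability for elliptic equilibria}
Given a neighborhood $U$ of the origin, the origin is \emph{$U$-Lyapunov unstable} if each of its neighborhoods contains a point whose forward orbit leaves $U$.

\begin{thmx}\label{A}
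Let $d\ge3$, $\rho>0$, and let $\omega\in\R^d$ be indefinite. Assume that $F_0\in\mathcal M^d_\rho(\omega)$ satisfies \eqref{H} for three coordinates among which $\omega$ takes both signs. Then there is a neighborhood $U$ of the origin such that, for all $\delta>0$ and $l\ge2$, some $F\in\mathcal P^d_\rho$ has the following properties:
\begin{itemize}
\item $\|F-F_0\|_\rho<\delta$;
\item $F-F_0=O(|z|^{2l})$;
\item the origin is $U$-Lyapunov unstable for $F$.
\end{itemize}
If $F_0$ is entire, so is $F$.
\end{thmx}

Taking $f$ quadratic settles the case left open in \cite{Fa}.

\begin{cor}
Every indefinite $\omega\in\R^3$, Diophantine or not, is the frequency of a Lyapunov unstable elliptic equilibrium of a real entire Hamiltonian on $\R^6$.
\end{cor}

\subsection*{Density of Lyapunov unstable equilibria}

\begin{thmx}\label{B}
Let $d\ge3$, $\rho>0$, and let $H\in\mathcal P^d_\rho$ have an indefinite elliptic equilibrium at the origin. For every $\delta>0$ there are a real polynomial $R$ with $\|R\|_\rho<\delta$, an integer $N$ and a neighborhood $U$ of the origin with the following property. For $g$ in a residual subset of the unit ball of $\cE_N$, the origin is a $U$-Lyapunov unstable elliptic equilibrium of $H+R+g$.

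In particular, $H$ is a limit in $\mathcal P^d_\rho$ of Hamiltonians with a Lyapunov unstable elliptic equilibrium at the origin.
\end{thmx}

The two stable situations recalled in the introduction are defined by open conditions on the $4$-jet. Hence neither $d\ge3$ nor indefiniteness can be dropped from these theorems.

\subsection{Lyapunov instability for Lagrangian invariant tori}
Let $\T=\R/2\pi\Z$, and define instability of an invariant torus in the same way. Analytic examples of unstable tori are constructed in \cite{FF}, and the following approximation result is proved in \cite{FPSS} for $d\ge5$.

\begin{thmx}\label{C}
Let $d\ge3$ and $\rho,\sigma>0$. Let $F_0=f(I)$, as in \eqref{f}, be real, bounded and holomorphic on the polydisc of radius $\rho$ in $\mathbb C^d$, and satisfy \eqref{H}. Then $\T^d\times\{0\}$ has a neighborhood $U$ such that, for all $\delta>0$ and $l\ge2$, it is $U$-Lyapunov unstable for some real-analytic $F(\theta,I)=F_0(I)+O(|I|^l)$ with $|F-F_0|<\delta$ on $\{|\operatorname{Im}\theta_j|<\sigma,\ |I_j|<\rho\}$.
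\end{thmx}

\subsection{Organization of the paper}
Section \ref{sA} states Theorem \ref{D} and deduces Theorems \ref{A} and \ref{C}. Section \ref{sB} deduces Theorem \ref{B}. Section \ref{sD} reduces Theorem \ref{D} to statements on the geometry of the cylinder, on drift and on genericity. These are proved in Sections \ref{scyl}, \ref{sdrift} and \ref{sgen}.

\section{Proof of Theorems \ref{A} and \ref{C}}\label{sA}

\subsection{Drift along a chain of resonant boxes}
Fix an integer $m\ge0$ and a constant $C_*\ge1$. Only $m=0$ is needed in this section. Consider the coordinates
\[
(t,x,\varphi)\in\T^3,\quad |y|\le10,\quad |p|\le3,\quad \zeta_j=(\psi_j,P_j)\in[-1,1]^2\quad(1\le j\le m).
\]

\begin{defn}
An \emph{$(r,\eta)$-box} is a subset $\cD$ of a regular energy level, equipped with such coordinates, with the following property. After a positive change of time, the flow on $\cD$ is that of a smooth Hamiltonian $K$ with time $t$ and conjugate pairs $(x,y)$, $(\varphi,J)$, $(\psi_j,P_j)$, where $J=p+\beta y$, and it reads
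\begin{equation}\label{box}
\begin{aligned}
\dot x&=\alpha+\lambda(by-\beta p+*),&\dot\varphi&=\lambda(p+*),&\dot\psi_j&=\lambda_j(P_j+*),\\
\dot y&=\lambda\,*,&\dot p&=\lambda(\sin\varphi+*),&\dot P_j&=\lambda_j(\psi_j+*).
\end{aligned}
\end{equation}
Each $*$ has $C^r$ norm at most $\eta$ on every \emph{slice} $\{t=\mathrm{const}\}$. The constant $\alpha$ is arbitrary, $C_*^{-1}\le|b|\le C_*$, $|\beta|\le C_*$, and, with $\lambda_{m+1}=\lambda\neq0$, we require $|\lambda_1|\le1$ and $|\lambda_{j+1}|\le\eta|\lambda_j|$.

A \emph{chain} is a finite sequence of boxes in one energy level, with a common coordinate $t$, such that the part $\{|y-3|\le1;\ |\varphi|,|p|,|\zeta_j|\le\frac12\}$ of each box lies in the next one, and the change of coordinates there is uniformly $\eta$-close to $y\mapsto y-3$.

Suppose that the Hamiltonian depends on a parameter $g$ in an open ball $\mathcal O$ of a separable Banach space $\mathcal X$. A chain is \emph{rich} if it is defined for all $g\in\mathcal O$ with the same constants and if, for each box and each $k$, the map $g\mapsto K_g\in C^k(\cD)$ is smooth and its differential has dense range at every point.
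\end{defn}

\begin{thmx}\label{D}
There are $r$ and $\eta>0$, depending only on $m$ and $C_*$, with the following property. Given a rich chain of $(r,\eta)$-boxes, for $g$ in a residual subset of $\mathcal O$, every open forward invariant subset of the energy level that contains the first box meets the last one.
\end{thmx}

Boxes will come from isoenergetic reduction. Let $(\theta,I)$ be action-angle variables and let $k_t,k_x,k_1,\dots,k_{d-2}$ be a basis of $\Z^d$. The formulas
\begin{equation}\label{lattice}
t=k_t\cdot\theta,\quad x=k_x\cdot\theta,\quad\varphi_j=k_j\cdot\theta,\qquad I=p_tk_t+yk_x+\textstyle\sum_jJ_jk_j
\end{equation}
define canonical coordinates. Where $\partial_{p_t}F>0$, a level of $F$ is locally a graph $p_t=-K$, and its orbits are those of $K$ with time $t$. A variation $\dot F$ of $F$ induces $\dot K=\dot F/\partial_{p_t}F$. By the Weierstrass theorem, the density required for richness holds as soon as the variations of $F$ include all products of polynomials with a fixed function that has no zero on the boxes.

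\subsection{Proof of Theorem \ref{A} assuming Theorem \ref{D}}
We shall take
\begin{equation}\label{F}
F=F_0+F_0^{\,l}\,g_0+F_0^{\,l+1}g,
\end{equation}
where $g_0,g\in\cE$ depend only on the three degrees of freedom in \eqref{H}. The other actions are then first integrals. Setting them equal to zero, we may assume $d=3$.

\smallskip\noindent\emph{Step 1: resonant arcs.}
The vectors of $\omega^\perp$ with positive entries form a non-empty open cone. Choose $v$ in it with $Q(v,v)\ne0$, and a unit vector $\xi\in\omega^\perp$ with $Q(\xi,v)=0$. By \eqref{H}, $Q(\xi,\xi)\ne0$. Hence the equations $f=0$, $\xi\cdot\nabla f=0$ define a curve $I(s)=sv+O(s^2)$. Fix $s_0>0$ so small that $I(s)$ has positive entries for $0<s\le s_0$ and that, for $0\le s\le s_0$,
\begin{equation}\label{arc}
\omega\cdot\nabla f>0,\qquad D^2f(\xi,\xi)\ne0,\qquad D^2f\text{ is non-degenerate on }(\nabla f)^\perp.
\end{equation}
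Put $U=\{|I|<|I(s_0)|/2\}$.

We choose primitive vectors $k^{(n)}\in\Z^3$ inductively, subject to two conditions:
\begin{enumerate}
\item $k^{(n)}\cdot\nabla f>0$ on $I([0,s_0])$;
\item the equations $f=0$, $k^{(n)}\cdot\nabla f=0$ define a compact arc $\Gamma_n\subset\R^3_{>0}$ joining $\{|I|<1/n\}$ to the exterior of $\overline U$, on which \eqref{arc} holds with $k^{(n)}$ in place of $\xi$, and on which $k^{(j)}\cdot\nabla f>0$ for all $j<n$.
\end{enumerate}
By the implicit function theorem and (1) for $j<n$, condition (2) holds whenever the direction of $k^{(n)}$ is close enough to $\xi$. Condition (1) defines an open cone containing $\xi+\tau\omega$ for all $\tau>0$. Since rational directions are dense, the choice is possible.

For $k=k^{(n)}$, the function $f_n=\prod_iI_i^{|k_i|/2}\cos(k\cdot\theta)$ is a polynomial in $z$. We set $g_0=\sum_nb_nf_n$, with $b_n>0$ to be chosen.

\smallskip\noindent\emph{Step 2: the energy as a small parameter.}
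Fix $n$. For small $e>0$ and $\|g\|<1$, solving \eqref{F} for $F_0$ shows that near $\{F_0=0\}$ the level $\{F=e\}$ has the equation
\[
F_0+e^lg_0+O(e^{l+1})=e.
\]
Remainders are measured in any fixed $C^k$ norm, uniformly in $g$. The divisors $k^{(j)}\cdot\nabla f$, $j<n$, do not vanish near $\Gamma_n$. One averaging step, $O(e^l)$-close to the identity and independent of $g$, therefore removes $f_1,\dots,f_{n-1}$ at the cost of an error $O(e^{2l})$.

Complete $k^{(n)}$ to a basis $k_t,k_x,k^{(n)}$ with $k_t\cdot\nabla f>0$ on $\Gamma_n$. This is possible because $\Z^3/\Z k^{(n)}$ is a lattice of linear forms on the plane $(k^{(n)})^\perp$, and the forms that are positive on $\nabla f(\Gamma_n)$ make up an open cone containing $\omega$. Reduction in the coordinates \eqref{lattice} gives
\[
K=K_0(y,J)+e^lb_n\bigl(c(y,J)\cos\varphi+O(\tau_n)\bigr)+O(e^{l+1}),\qquad\tau_n=b_n^{-1}\sum_{j>n}b_j\|f_j\|.
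\]
Here $p_t=-K_0$ is the surface $f=e$, and $c>0$. For small $e$, the constant in $O(\tau_n)$ does not depend on the sequence $(b_j)$.

\smallskip\noindent\emph{Step 3: boxes.}
The curve $\partial_JK_0=0$ is $O(e)$-close to $\Gamma_n$. The Hessian of $K_0$ is a positive multiple of the restriction of $D^2f$ to $(\nabla f)^\perp$. By (2), along the curve,
\[
D^2K_0=a\bigl((dJ-\beta\,dy)^2+b\,dy^2\bigr),\qquad a,b\ne0,
\]
where $b,\beta$ obey the bounds of a box with some $C_*=C_*(n)$. The curve is a graph over $y$ with slope $\beta$. Changing the sign of $k_x$ if necessary, $y$ increases towards its outer end.

At a point $(y_0,J_0)$ of the curve put $\mu=e^lb_nc(y_0,J_0)$. Shifting $\varphi$ by $\pi$ changes the sign of $c$, so we may assume $a\mu>0$. Let $\eps=\sqrt{\mu/a}$. Replace $(y,J)$ by $(y_0,J_0)+\eps(y,J)$ and divide $K$ by $\eps$. Up to a constant, the result is
\[
\alpha y+a\eps\Bigl[\tfrac12(J-\beta y)^2+\tfrac12by^2+\cos\varphi+O(\tau_n)+o(1)\Bigr]\qquad(e\to0).
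\]
Choose $(b_j)$ decreasing so fast that $\|F_0^lg_0\|_\rho<\delta/2$ and that each $\tau_n$ is sufficiently small for the constants $r,\eta$ which Theorem \ref{D} assigns to $C_*(n)$. Then choose $e=e_n$ small. We obtain an $(r,\eta)$-box at each point of the curve. Moving $y_0$ by $3\eps$ changes the coordinates $(y,p)$ into $(y-3,p)+O(\eps)$, so finitely many of these boxes form a chain along $\Gamma_n$. It is rich because $F_0^{l+1}$ has no zero on $\{F=e_n\}$.

\smallskip\noindent\emph{Step 4: conclusion.}
Take $g$ in the intersection of the residual sets given by these chains, with $\|F_0^{l+1}g\|_\rho<\delta/2$. Suppose that the forward orbit $W$ of an open neighborhood of the origin stays in $U$. For large $n$, $W$ contains the first box of the $n$-th chain. By Theorem \ref{D} it meets the last box, which is disjoint from $U$. This contradiction proves Theorem \ref{A}.\qed

\subsection{Proof of Theorem \ref{C} assuming Theorem \ref{D}}
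The actions now need not be positive, so any $v\in\omega^\perp$ with $Q(v,v)\ne0$ can be used. Take $f_n=\cos(k^{(n)}\cdot\theta)$, and replace $\cE$ by the space of real functions $\sum g_{k,\alpha}e^{ik\cdot\theta}I^\alpha$ with $\sum|g_{k,\alpha}|(|k|+|\alpha|)!<\infty$. Steps 1--4 are otherwise unchanged.\qed

\section{Proof of Theorem \ref{B}}\label{sB}

Put $n=d-2$. We make the frequency satisfy $n$ resonances of different orders. On the zero energy level, the weakest one produces the pendulum in \eqref{box}, and the others produce the variables $\zeta_j$. In this section $|k|$ is the $\ell^1$ norm.

\subsection{Choice of the frequency}
After a small change of the quadratic and quartic terms of $H$, the frequency $\omega$ has no resonance of order at most $4$, and the quadratic form $Q$ of the Birkhoff normal form is non-degenerate on $\omega^\perp$. The form $Q$ then varies continuously with the $4$-jet. Choose $v\in\omega^\perp$ with positive entries and $Q(v,v)\ne0$. Then $Q$ is non-degenerate on the $n$-dimensional space $L_n=\{k\in\omega^\perp:Q(k,v)=0\}$. Choose a complete flag $0=L_0\subset\dots\subset L_n$ of subspaces on which $Q$ is non-degenerate, and vectors $\xi_j\in L_j$ with
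\[
|\xi_j|=\operatorname{dist}(\xi_j,L_{j-1})=2-2^{-j}.
\]

There are vectors $k_1,\dots,k_n$, forming part of a basis of $\Z^d$, and an arbitrarily large number $T$, such that $k_j/T$ is arbitrarily close to $\xi_j$ for all $j$. Indeed, approximate the $\xi_j$ by rational vectors and clear denominators. This gives an integer $n\times d$ matrix, with Smith form $A_1(D\,|\,0)A_2$. Let $\Sigma$ have entries $1$ at the positions $(j,j+1)$ and $0$ elsewhere. For every integer $i$, the minor of $i(D\,|\,0)+\Sigma$ on the columns $2,\dots,n+1$ equals $1$. So the rows of $A_1(i(D\,|\,0)+\Sigma)A_2$ have the required properties for large $i$.

Let $\cL_j=\Z k_1+\dots+\Z k_j$ and $N_j=\min\{|k|:k\in\cL_j\setminus\cL_{j-1}\}$. Then $N_j/T$ is close to $2-2^{-j}$, and the minimum is attained only at vectors whose $k_j$-coefficient is $\pm1$. We may thus assume
\begin{equation}\label{orders}
5\le N_1<\dots<N_n\le2N_1-5,\qquad N_n-N_j<4(N_{j+1}-N_j)\quad(j<n).
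\end{equation}
The plane $\cL_n^\perp$ passes close to $\omega$, and almost every vector in it has resonance lattice exactly $\cL_n$. Change the quadratic part of $H$ so that $\omega$ becomes such a vector. Adjust $v$ slightly so that $\omega\cdot v=0$ and $Q(k_j,v)=0$ for the new $\omega$ and $Q$. If the approximations are close enough, $v$ still has positive entries and $Q$ is non-degenerate on $\omega^\perp$ and on the span of each $\cL_j$.

\subsection{Choice of the resonant terms}
Let $N=N_n$. By Birkhoff normalization there are local analytic symplectic coordinates, depending only on the $N$-jet of $H$, in which for every $g\in\cE_N$
\begin{equation}\label{nf}
H+g=f(I)+\sum_{k\in\cL_n,\ 0<|k|\le N}c_k(I)\prod_iI_i^{|k_i|/2}e^{\sqrt{-1}\,k\cdot\theta}+O(|z|^{N+1}).
\end{equation}
Here $H(0)=0$, and $f$ and the $c_k$ are polynomials. Use \eqref{lattice}. Since $k_t\notin\cL_n$, we may assume $k_t\cdot\omega>0$. Write $f=0$ as $p_t=-K_0(y,J)$. The equation $\partial_JK_0=0$ defines a curve through the origin, tangent to $v$, which we parametrize by $y=\sigma$. After rescaling $v$ and possibly changing the sign of $k_x$, it is $I=\sigma v+O(\sigma^2)$.

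Let $\Delta y,\Delta J$ be the displacements from the point $\sigma$ of this curve. Completing squares gives
\begin{equation}\label{squares}
D^2K_0=\sum_{j<n}a_jP_j^2+a_n\bigl((\Delta J_n-\beta\Delta y)^2+b\,\Delta y^2\bigr),
\end{equation}
where $P_j-\Delta J_j$ is a linear combination of $\Delta J_{j+1},\dots,\Delta J_n,\Delta y$. All coefficients are analytic at $\sigma=0$, and $a_j,b$ do not vanish there.

The terms of degree $N_j$ in \eqref{nf} with $k\in\cL_j\setminus\cL_{j-1}$, evaluated at $I=v$, add up to
\[
\operatorname{Re}\bigl(C_j(\varphi_1,\dots,\varphi_{j-1})e^{\sqrt{-1}\,\varphi_j}\bigr).
\]
Adding a resonant homogeneous polynomial of degree $N_j$ to $H$ adds the same polynomial to the normal form in that degree and does not affect lower degrees. For $j=1,\dots,n$ in turn, we make an arbitrarily small such change so that $C_j(\varphi_1^0,\dots,\varphi_{j-1}^0)\ne0$. We then let $\varphi_j^0$ be the critical point of the resulting sinusoid at which its second derivative has the sign of $-a_j$. The sum of all changes made to $H$ is the polynomial $R$.

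\subsection{The boxes}
All estimates below are for $\sigma\to0^+$, uniformly in $\|g\|<1$. Put $\eps_j=\sigma^{N_j/4}$. Consider the complex domain where the actions are within a small multiple of $\sigma$ of the point $\sigma$ and the angles have bounded imaginary part. There the zero level of \eqref{nf} is $p_t=-K$, with
\[
K=K_0(y,J)+\sum_{j=1}^nV_j(y,J,\varphi_1,\dots,\varphi_j)+O(\sigma^{1/2}\eps_n^2).
\]
The function $V_j=O(\eps_j^2)$ is the sum of the terms with $k\in\cL_j\setminus\cL_{j-1}$, divided by $\partial_{p_t}f$ and evaluated at $p_t=-K_0$. The second order terms in the solution for $p_t$ are $O(\eps_1^4/\sigma)$, and belong to the remainder by \eqref{orders}. By Cauchy's estimates, an action derivative of $V_j$ or of the remainder costs a factor $O(1/\sigma)$.

At the central actions, solve $\partial_{\varphi_j}V_j=0$ successively for $\varphi_j^*=\varphi_j^0+O(\sigma^{1/2})$. At this point let $\mu_j=-\partial^2_{\varphi_j}V_j$. Then $|\mu_j|\asymp\eps_j^2$ and $a_j\mu_j>0$. Define
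\[
s_j=\sqrt{\mu_j/a_j}\asymp\eps_j,\qquad\lambda_j=a_js_j,\qquad\kappa_j=\sqrt{s_n/s_j},\qquad\kappa_0=0.
\]
From \eqref{orders} we get $\lambda_{j+1}=o(\lambda_j)$ and
\begin{equation}\label{scales}
\eps_1^2/\sigma=o(\eps_n),\quad\eps_1/\sigma=o(\kappa_1),\quad\kappa_{j-1}=o(\kappa_j),\quad\eps_{j+1}^2=o(\eps_j^2\kappa_j).
\end{equation}

The coordinates conjugate to $P_1,\dots,P_{n-1},\Delta J_n,\Delta y$ are $\psi_1,\dots,\psi_n,x'$. Here $\psi_j$ is $\varphi_j-\varphi_j^*$ plus a real combination of the $\varphi_i-\varphi_i^*$ with $i<j$, and $x'$ is $x$ plus such a combination with $i<n$. We keep $\varphi_1,\dots,\varphi_{n-1}$ in small intervals, so this is a chart in which $\psi_n$ and $x'$ are angles. As box coordinates we take $t,x',\psi_n$ and
\[
\Delta y/s_n,\qquad\Delta J_n/s_n,\qquad\psi_j/\kappa_j,\qquad P_j/(s_j\kappa_j)\quad(j<n).
\]
Since $s_j\kappa_j^2=s_n$, they are canonical for the Hamiltonian $K/s_n$.

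We check \eqref{box}, with $m=n-1$, on a fixed complex neighborhood of the box. All action displacements there are $O(\eps_1)$. The equations for $x'$ and $\psi_j$ differ from those of the $2$-jet of $K_0$ by $O(\eps_1^2/\sigma)=o(\eps_n)$, whereas $|\lambda_j|\kappa_j\gtrsim\eps_n$. Next, $V_i$ does not depend on $\psi_j$ for $i<j$. Therefore
\begin{align*}
\dot P_j&=\mu_j\psi_j+\eps_j^2\,O(\kappa_j^2+\kappa_{j-1}+\eps_1/\sigma)+O(\eps_{j+1}^2)=\mu_j\psi_j+o(\eps_j^2\kappa_j)\quad(j<n),\\
\dot J_n&=\mu_n\sin\psi_n+\eps_n^2\,O(\sigma^{1/2}+\kappa_{n-1}+\eps_1/\sigma),\qquad\dot y=O(\sigma^{1/2}\eps_n^2).
\end{align*}
After rescaling, these are the equations \eqref{box} with $*=o(1)$. By Cauchy's estimates the same holds in $C^r$.

The centers $\varphi_j^*$, the coefficients in \eqref{squares} and the functions $\log s_j$ have $\sigma$-derivatives $O(1/\sigma)$. The tangent to the curve is $\{P_j=0,\ \Delta J_n=\beta\Delta y\}$. Hence the passage from the box at $\sigma$ to the box at $\sigma+3s_n$ is $y\mapsto y-3$ up to $O(\eps_n/(\sigma\kappa_1))=o(1)$.

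\subsection{Conclusion}
Fix a small $\sigma_0$, and a small neighborhood $U$ of the origin disjoint from the boxes with $\sigma\in[\sigma_0/2,\sigma_0]$. For each integer $i\ge3$, the steps $\sigma\mapsto\sigma+3s_n$ lead from $\sigma_0/i$ into this interval and define a chain. It is rich, since $\cE_N$ contains all polynomial multiples of $|z|^{2N}$. Intersect the residual sets given by Theorem \ref{D} and argue as in Step 4 of Section \ref{sA}. This proves Theorem \ref{B}.\qed

\section{Proof of Theorem \ref{D}}\label{sD}

From now on, $o(1)$ denotes a quantity that tends to zero with $\eta$ in the $C^k$ norm on slices, uniformly over all boxes with given $m,C_*$. The integer $k$ is as large as we wish, provided that $r$ is large. The orbits in a box are the characteristics of $d\Theta$, where
\[
\Theta=y\,dx+J\,d\varphi+\textstyle\sum_jP_j\,d\psi_j-K\,dt.
\]
We write $\phi^\tau$ for the flow. The \emph{core} of the box is $\{|y|<5;\ |\varphi|,|p|,|\zeta_j|<\kappa\}$, where $\kappa>0$ is a small constant depending only on $m,C_*$. For an open forward invariant set $W$, let $\cA=\cA(W)$ be the closure of the union of those $\omega$-limit sets of points of $W$ which are non-empty and contained in the core. It is compact and invariant.

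\subsection{The cylinder and its splitting}

\begin{prop}\label{cyl}
Each box contains a locally invariant graph $\Lambda$ over $\{(t,x,y):|y|\le7\}$, which is $o(1)$-close to $\{\varphi=p=\zeta_j=0\}$ and contains every compact invariant subset of the core. It has the following properties.
\begin{enumerate}
\item On $\Lambda$ we have $\dot x=\alpha+\lambda(by+o(1))$ and $\dot y=\lambda\,o(1)$. There is a coordinate $Y$, with $\partial_yY>0$, such that $\Theta|_\Lambda$ differs by an exact form from
\[
\vartheta=Y\,dx-h(t,x,Y)\,dt.
\]
\item Each strip $|y-a|<1/20$, $|a|\le6$, contains an invariant graph $\mathcal T_a$ over $\T^2$ on which the flow is minimal.
\item On $\Lambda\cap\{|y|\le5\}$ there are functions $E,G$ and an embedding $S$ into $\Lambda$ such that
\begin{equation}\label{exact}
S^*\vartheta+E\,dt=\vartheta+dG.
\end{equation}
The map $S$ preserves $t$ and is $o(1)$-close to a rotation in $x$.
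\item Let $z\in\cA(W)$ with $|y(z)|\le4$. If $E$ takes both signs on an arc of the orbit of $z$, then this arc contains a point $z'$ with $S(z')\in\cA(W)$.
\end{enumerate}
\end{prop}

The function $E$ measures the distance between the unstable and stable manifolds of $\Lambda$. On $\{E=0\}$, and where these manifolds are suitably transverse, $S$ is the scattering map of \cite{DLS}.

Let $X=\partial_t+h_Y\partial_x-h_x\partial_Y$ be the vector field on $\Lambda$. We express $h,S,E,G$ in the coordinates $(t,x,Y)$ and normalize $G$ to vanish at a fixed point. A dot on these objects denotes the first variation with respect to $g$. We put
\[
L=\dot G-(Y\circ S)\,(x\circ S)^{\textstyle\cdot}.
\]

\begin{prop}\label{var}
For a box of a rich chain, $h,S,E,G$ are $C^3$ jointly in the point and in any finite number of linear parameters in $g$, with derivatives continuous in $g$. For every $g$ and every smooth function $f$ on $\Lambda$, each of the following is a limit in $C^2(\{|y|\le5\})$ of variations along directions of $\mathcal X$:
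\begin{enumerate}
\item[(a)] $\dot h=f$;
\item[(b)] $\dot h=0$, $\ \dot E=-(Xf)\circ S$, $\ L=-f\circ S+\mathrm{const}$.
\end{enumerate}
\end{prop}

\subsection{The splitting potential of an invariant graph}
An \emph{invariant graph} is an invariant subset $\gamma\subset\Lambda$ of the form $Y=\gamma(t,x)$, with $\gamma$ continuous on $\T^2$. We lift everything to $(t,x)\in\R^2$ and denote the projection to this plane by $\pi$.

Two points of $\gamma$ in the same slice satisfy $|\Delta y|\le|\Delta x|$. Otherwise, by Proposition \ref{cyl}(1), $\Delta x$ would change sign within the time $\pm2/|\lambda b|$, which is impossible on a graph. Thus invariant graphs are Lipschitz, locally uniformly in $g$. If $\gamma\subset\{|y|\le4\}$, it follows that $S(\gamma)$ is a Lipschitz graph $Y=\tilde\gamma(t,x)$, and that $\pi\circ S$ is uniformly bi-Lipschitz on the slices of $\gamma$.

Since $X$ is tangent to $\gamma$ and spans the kernel of $d\vartheta$, the Lipschitz form $\vartheta|_\gamma$ is closed. It has a primitive $u\in C^{1,1}(\R^2)$:
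\begin{equation}\label{HJ}
\partial_xu=\gamma,\qquad\partial_tu+h(t,x,\gamma)=0,\qquad u-cx+at\ \text{ is periodic},
\end{equation}
for some constants $c=c(\gamma)$ and $a=a(\gamma)$. Define $\tilde u$ and the \emph{splitting potential} $B$ by
\[
\tilde u(\pi S(z))=u(\pi z)+G(z)\quad(z\in\gamma),\qquad B=\tilde u-u.
\]
The function $B$ is periodic. Put $\tilde E(\pi S(z))=E(z)$ for $z\in\gamma$. By \eqref{exact}, $d\tilde u=\vartheta|_{S(\gamma)}+\tilde E\,dt$. So $B$ is $C^{1,1}$, and
\begin{equation}\label{dB}
\partial_xB=\tilde\gamma-\gamma,\qquad\partial_tB+\tilde v\,\partial_xB=\tilde E,
\end{equation}
where $\tilde v(t,x)$ is the mean of $h_Y$ between $\gamma$ and $\tilde\gamma$.

\begin{prop}\label{gen}
For a box of a rich chain and $g$ in a residual subset of $\mathcal O$:
\begin{enumerate}
\item[(G1)] $E$ does not vanish identically on any arc of an orbit in $\{|y|\le4\}$;
\item[(G2)] every invariant graph in $\{|y|\le4\}$ has irrational rotation number;
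\item[(G3)] for every such graph, the set of points of $\R^2$ where $B$ attains its minimum has only bounded components.
\end{enumerate}
\end{prop}

\subsection{Diffusion along the cylinders}
Call an invariant torus in $\Lambda$ \emph{essential} if its slice $t=0$ is a non-contractible Jordan curve.

\begin{prop}\label{drift}
Assume {\rm(G1)} and {\rm(G3)}. If $\cA(W)$ contains an essential invariant torus lying in $\{|y|<1\}$, then it contains $\mathcal T_3$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{D}]
Let $g$ satisfy Proposition \ref{gen} in each box, and let $W$ contain the first box. Then $\mathcal T_0\subset\cA(W)$ in that box, and hence $\mathcal T_3\subset\cA(W)$. By Proposition \ref{cyl}(2), the $\omega$-limit sets which approach $\mathcal T_3$ lie in $\Lambda\cap\{|y-3|<1/2\}$, hence in the core of the next box. So $\mathcal T_3$ belongs to the set $\cA(W)$ of the next box, where it is an essential torus in $\{|y|<1\}$. By induction, $\cA(W)\ne\emptyset$ in the last box, which therefore meets $W$.
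\end{proof}

\section{Normally hyperbolic cylinders: proof of Propositions \ref{cyl} and \ref{var}}\label{scyl}

We use three classical results.

\emph{Persistence} \cite{HPS,Fe} (see also \cite{DLS}). Suppose that a smooth diffeomorphism has a compact normally hyperbolic invariant manifold without boundary, along which the derivatives of its iterates grow at most polynomially. For each $k$ there is $k'$ such that every $C^{k'}$-close map has a nearby invariant manifold, which is the maximal invariant set of a fixed neighborhood. The points whose forward (backward) orbit stays in this neighborhood form a local stable (unstable) manifold. It is invariantly fibered over the invariant manifold, and its orbits are exponentially asymptotic to those of their base points. The manifolds and fibrations are $C^k$ and depend continuously on the map in that topology. The same holds with finitely many parameters, which can be added as variables.

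\emph{The small twist theorem} \cite{Mo} (see \cite{Or} for this form). Consider a map
\[
(x,y)\mapsto(x+\alpha+\epsilon(y+f_1),\ y+\epsilon f_2),\qquad0<\epsilon<1,
\]
of a given annulus, such that every non-contractible Jordan curve meets its image. If $f_1,f_2$ are small in $C^k$, for a fixed $k$ and with a threshold independent of $\alpha,\epsilon$, then there is a non-contractible invariant curve on which the map is conjugate to an irrational rotation.

\emph{Birkhoff's theorem} \cite[Chapter I]{He}. Let an area-preserving $C^1$ twist map of a compact annulus leave invariant a relatively open sub-annulus which contains one boundary circle and whose closure misses the other. Then the frontier of this sub-annulus is a Lipschitz graph.

\subsection{Construction of the cylinder}
Let $M_0=\cD$ and suppose that $m\ge1$. Multiply all terms of \eqref{box}, except $\alpha$ and the linear part of the equation for $\zeta_1$, by a fixed cut-off equal to $1$ on a slightly smaller box. We may then regard $y,p,\zeta_2,\dots,\zeta_m$ as periodic variables. Gronwall's inequality, applied in the coordinate $x-\alpha t$, shows that the map over the time $2\pi\lceil1/|\lambda_1|\rceil$ is $O(\eta)$-close in $C^r$ to the product of a rotation in $x$, a hyperbolic linear map in $\zeta_1$ and the identity. These products lie in a compact family. Hence persistence applies with uniform constants, for every initial time.

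By uniqueness, the flow carries the resulting manifolds into one another. We obtain a graph $M_1=\{\zeta_1=o(1)\}$, locally invariant for the true flow in the smaller box. The equations on $M_1$ again have the form \eqref{box}, without $\zeta_1$ and with errors $o(1)$. Repeating the argument gives $M_0\supset M_1\supset\dots\supset M_m=:M$, where $M$ has coordinates $(t,x,y,\varphi,p)$.

We make one more step, on the time scale $1/|\lambda|$, cutting off only the errors and the term $by$. The model now has the normally hyperbolic manifold $\{\varphi=p=0\}$. Its continuation is $\Lambda=:M_{m+1}$. For small $\kappa$, a compact invariant subset of the core lies successively in $M_1,\dots,M_{m+1}$.

On the slices of each $M_j$, the form $d\Theta$ is $o(1)$-close to the standard symplectic form. Write $\Theta|_\Lambda=\Theta_xdx+\Theta_ydy+\Theta_tdt$ and subtract $d\int_0^y\Theta_y\,dy$. What remains is $Y\,dx-h\,dt$ with $\partial_yY=1+o(1)$. This proves item (1).

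The period map on a slice of $\Lambda$ is exact, and equals
\[
(x,y)\mapsto\bigl(x+2\pi\alpha+2\pi\lambda(by+o(1)),\ y+\lambda\,o(1)\bigr).
\]
After a linear rescaling of $y$, the small twist theorem gives minimal invariant tori in all strips of width $1/10$. By Birkhoff's theorem their slices are graphs. This proves item (2). In particular, along an orbit starting in $\{|y|\le5.9\}$ the coordinate $y$ changes by less than $1/10$, and the cut-offs play no role.

\subsection{The map $S$}
The section $Z=\{\varphi=\pi,\ |p-2|<1/2\}\subset M$ is transverse to the flow, so $d\Theta|_Z$ is symplectic. In the model, the stable and the unstable fibers each have a branch
\[
p=2\sin(\varphi/2),\qquad y=\mathrm{const},\qquad x+\beta\varphi=\mathrm{const},\qquad0<\varphi<2\pi,
\]
which crosses $Z$ transversally. Following the corresponding branches of the fibers of $z\in\Lambda$ in $M$ up to $Z$, we get embeddings $j^s,j^u$ into $Z$. They preserve $t$ and are $o(1)$-close to those of the model.

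The forms $(j^{s})^*\Theta-\vartheta$ and $(j^{u})^*\Theta-\vartheta$ are exact, by the following argument from \cite{DLS}. A vector tangent to a stable fiber is contracted at a rate close to $|\lambda|$. Any vector tangent to a slice of $W^s(\Lambda)$ grows at a rate $o(|\lambda|)$ at most. Since $d\Theta$ is invariant and has the flow direction in its kernel, the fibers lie in the kernel of $d\Theta|_{W^s(\Lambda)}$. By Cartan's formula, sliding along them changes $\Theta$ by an exact form. The unstable case is symmetric.

Let $N$ be the vector field on $Z$ with $\iota_Nd\Theta=dt$. It is tangent to the slices and spans the kernel of $d\Theta$ on them, so its direction is close to that of $\partial_p$. Give the coordinates $(z,e)$ to the image of $j^s(z)$ under the time-$e$ flow of $N$. This flow preserves $t$ and $d\Theta$. Hence $d\Theta|_Z=d\vartheta+de\wedge dt$, and $\Theta|_Z-\vartheta-e\,dt$ is exact. Define $S$ and $E$ by
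\[
j^u(z)=(S(z),E(z)).
\]
Then \eqref{exact} holds for some function $G$. In the model, $S$ is the rotation by $\pm2\pi\beta$. This proves item (3).

\subsection{Crossing the stable manifold}
Put $W_0=W\cap\cD$. Let $W_j\subset M_j$ be the set of base points of the local stable fibers of $M_j$ in $M_{j-1}$ which meet $W_{j-1}$. Each $W_j$ is open in $M_j$, and is forward invariant along orbits that stay away from the region of the cut-offs. We claim that
\begin{equation}\label{AW}
\cA\cap\{|y|<4.5\}=\overline{W_{m+1}}\cap\{|y|<4.5\}.
\end{equation}
If a point of $W$ has its $\omega$-limit set in the core, a late point of its orbit can be projected successively to $W_1,\dots,W_{m+1}$ without changing that limit set. This gives one inclusion. Conversely, each $z\in W_{m+1}$ with $|y|<4.5$ has the same $\omega$-limit set as some point of $W$. Hence $z\in\cA$ if $z$ is recurrent. Recurrent points are dense by Poincar\'e's theorem, and \eqref{AW} follows.

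Next, the local unstable fiber in $M$ of each $z\in\cA\cap\{|y|<4.5\}$ is a uniform limit of arcs in $W_m$. By \eqref{AW} it suffices to consider a recurrent $z\in W_{m+1}$. Take a short arc in $W_m$ through a point of the stable fiber of $z$, contained in the slice and tangent to the unstable cone field. Its late images contain arcs of a fixed length, tangent to the cones and centered ever closer to the orbit of $z$. Along return times of $z$, a subsequence of these arcs converges to an arc through $z$ whose backward images shrink at the normal rate. This limit is the local unstable fiber.

Now let $z$ be as in item (4), and let $\Gamma$ be a compact arc of its orbit on which $E$ takes both signs. For large $T$, the curve $j^u(\Gamma)$ is the image of an arc of the local unstable fiber of $\phi^{-T}z$ under the map of first arrival at $Z$. It is therefore a uniform limit of curves in $W_m\cap Z$. The coordinate $e$ changes sign on these curves, so they contain points $j^s(z_i)$. A subsequence of $(z_i)$ converges to $S(z')$ for some $z'\in\Gamma$. A forward image of $z_i$ lies in $W_{m+1}$, so $z_i\in\cA$ by \eqref{AW} and invariance. Thus $S(z')\in\cA$, and Proposition \ref{cyl} is proved.\qed

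\subsection{Proof of Proposition \ref{var}}
By persistence with parameters, there is $r_0$ such that the construction above turns $C^{r_0}$ families of Hamiltonians into $C^3$ families $h,S,E,G$, continuously. This gives the first assertion. It also shows that the first variation of these objects depends linearly and continuously on $\dot K\in C^{r_0}$. By richness, it suffices to realize (a) and (b) by families $K+sk$ with $k\in C^{r_0}$. The functions $k$ below are built from the invariant manifolds, and we take $r$ so large that they are $C^{r_0}$.

Each slice of $M_j$ is a symplectic submanifold of the slice of $M_{j-1}$. Given a function on $M_j$, supported away from the cut-offs, extend it to $M_{j-1}$ so that its differential vanishes on the symplectic normal bundle. Its Hamiltonian vector field is then tangent to $M_j$. Repeating this up to $M_0$, we get a function $k$ such that $K+sk$ has the same manifolds $M_1,\dots,M_j$, while $\Theta|_{M_j}$ changes by $-sk\,dt$. For $j=m+1$ this gives (a).

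For (b) we work on $M$. Use flow-box coordinates $(\xi,\tau)\in Z\times(-\tau_0,0)$, with $\tau_0$ small. Regard $f$ as a function on $Z$ independent of $e$, and cut it off away from $j^u(\{|y|\le5\})$. Take $k=f(\xi)\ell(\tau)$, where $\ell$ is a bump function with integral $1$. Then $\Lambda$, $h$, $j^s$ and $\Theta|_Z$ do not change. The orbits that define $j^u$ cross the flow box once.

The variation $\dot X$ of the vector field satisfies $\iota_{\dot X}d\Theta=(\partial_\tau k)\,dt-dk$. Restrict this identity to the directions of $Z$ and integrate in $\tau$. The first term integrates to zero. So the arrival point on $Z$ is displaced by $s\Xi+O(s^2)$, where $\iota_\Xi d\Theta|_Z=-df$. From $d\Theta|_Z=dY\wedge dx+d(e-h)\wedge dt$ we find
\[
\Xi=f_Y\,\partial_x-f_x\,\partial_Y-(Xf)\,\partial_e.
\]
As $\Xi$ preserves $t$, we have $\partial_sj^u=\Xi\circ j^u$, and so $\dot E=-(Xf)\circ S$. Differentiating \eqref{exact} with Cartan's formula gives $d\dot G=d\bigl((Yf_Y-f)\circ S\bigr)$. Hence $L=-f\circ S+\mathrm{const}$.\qed

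\section{Diffusion along the cylinders: proof of Proposition \ref{drift}}\label{sdrift}

Let $\mathcal C$ be the component of $\cA\cap\{t=0\}$ that contains the slice of the given torus. It is invariant under the period map. If it meets $\mathcal T_3$, then $\mathcal T_3\subset\cA$ by minimality. Suppose that it does not.

The component of the complement of $\mathcal C$ that contains the slice of $\mathcal T_3$, cut along that slice, is an invariant annulus. Apply Birkhoff's theorem to it and to its images in the other slices. Its lower frontier generates an invariant graph $\gamma\subset\cA\cap\{|y|\le4\}$, and no point of $\mathcal C$ lies strictly above $\gamma$. We shall find such a point.

\smallskip\noindent\emph{Step 1: sign changes.}
On the lift of $\gamma$, let $\Sigma=\overline{\{E>0\}}\cap\overline{\{E<0\}}$. Consider a small flow box in $\gamma$ around a point of $\Sigma$. The orbit segments on which $E$ takes a positive value form a non-empty open set, and so do those on which it takes a negative value. By (G1) these sets cover the interval of all segments, so they intersect. Proposition \ref{cyl}(4) now gives $S(\Sigma)\subset\cA$, because $\cA$ is closed.

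Identify $\gamma$ with $\R^2$ by $\pi\circ S$. By (G1) the set $\{\tilde E\ne0\}$ is dense, so the sign of $\tilde E$ extends to a locally constant function off $\Sigma$. Let $\hat E$ be the product of this sign with $\min(1,\operatorname{dist}(\cdot,\Sigma))$. It is continuous, vanishes exactly on $\Sigma$, and has the sign of $\tilde E$ wherever $\tilde E\ne0$.

\smallskip\noindent\emph{Step 2: a degree.}
By (G3), the set of minima of $B$ has a compact component. This component has a bounded open neighborhood whose boundary contains no minimum. Sard's theorem holds for $C^{1,1}$ functions on the plane \cite{Ba}. Hence a regular level slightly above $\min B$ contains a $C^1$ Jordan curve, bounding a disc $D$. Along it $\nabla B$ is a non-vanishing normal field, so its winding number is $1$.

By \eqref{dB}, the map $(\tilde E,\partial_xB)$ is obtained from $\nabla B$ by a continuous unipotent triangular matrix, and has the same winding number. The linear homotopy from $\tilde E$ to $\hat E$ creates no new zeros. Thus $(\hat E,\partial_xB)$ has degree $1$ on $D$ at the value $(0,\tau)$, for all $\tau$ in some interval $[0,\tau_0]$ with $\tau_0>0$.

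\smallskip\noindent\emph{Step 3: conclusion.}
By the Leray--Schauder continuation principle \cite{LS}, the solutions of $(\hat E,\partial_xB)=(0,\tau)$ in $D\times[0,\tau_0]$ contain a continuum joining $\tau=0$ to $\tau=\tau_0$. So there is a continuum $\Sigma'\subset\Sigma$ on which $\tilde\gamma-\gamma$ takes the values $0$ and $\tau_0$. The connected set $S(\Sigma')\subset\cA$ meets $\gamma$ and has a point strictly above it. Move its points along their orbits, in the lift, to the slice $t=0$. The resulting connected set has the same properties, and hence lies in $\mathcal C$. This is the desired contradiction.\qed

\section{Generic splitting: proof of Proposition \ref{gen}}\label{sgen}

\subsection{Parametric transversality: properties (G1) and (G2)}
We use the following standard argument three times. Let $\Psi_g$ be a map from a compact part of a surface to $\R^2$ or $\R^3$, built from $E$ and the flow on $\Lambda$. Suppose that at each zero of $\Psi_g$ the variations (a), (b) of Proposition \ref{var} span the target. By compactness and approximation, finitely many directions of $\mathcal X$ do so at all zeros. Sard's theorem, applied to this finite-dimensional family, shows that $0$ is a regular value of $\Psi_g$ for an open and dense set of $g$.

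For (G1), fix rationals $t_1<t_2<t_3<t_1+1$. On the slice $t=t_1$, $|y|\le4$, consider
\[
\Psi_g(z)=\bigl(E(\phi^{t_i-t_1}z)\bigr)_{i=1,2,3}.
\]
The values of $Xf$ at three distinct points are arbitrary, so the variations (b) span $\R^3$. Since the source has dimension two, generically $\Psi_g$ has no zero. Intersecting over all triples gives (G1).

For (G2) we follow the Kupka--Smale argument. Let $\Phi$ be the lifted period map and let $i/j$ be in lowest terms. A zero of $\Phi^j(z)-z-(2\pi i,0)$ lies on a simple closed orbit of period $2\pi j$, so the variations (a) move $\Phi^j(z)$ in any direction. Generically, then, these zeros are non-degenerate in $\{|y|\le4.5\}$, and finite in number modulo $2\pi$.

Next, take the difference of parametrizations of compact arcs of an unstable and a stable curve of the hyperbolic ones among them. These are defined locally in $g$. The orbit of an intersection point passes only once through a small neighborhood of that point. A variation (a), supported there just before $t=0$, moves the point on the unstable arc in any direction and fixes the point on the stable arc. Hence generically all such intersections are transverse.

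Suppose now that an invariant graph in $\{|y|\le4\}$ has rotation number $i/j$. Its slice carries finitely many periodic points. At each of them, the limits of right secants form a compact interval of rays in an open half-plane, invariant under $D\Phi^j$. So $D\Phi^j$ has a positive eigenvalue. This eigenvalue is not $1$, and the point is hyperbolic. An arc of the graph between consecutive periodic points then lies in both an unstable and a stable curve, contrary to transversality. This proves (G2).

\subsection{Unbounded sets of minima}
For an invariant graph $\gamma\subset\{|y|\le4\}$ let
\[
\Min(\gamma)=\{\pi z:\ z\in\gamma,\ B(\pi S(z))=\min B\}\subset\R^2.
\]
This set is closed and periodic, and $E$ vanishes above it by \eqref{dB}. Property (G3) says that its components are bounded.

Suppose that the rotation number $\varrho$ of $\gamma$ is irrational. Poincar\'e's semi-conjugacy gives a continuous function $\chi$ on $\R^2$, non-decreasing in $x$ and constant on the projected orbits of $\gamma$, such that $\chi-x+\varrho t$ is periodic. All but countably many levels of $\chi$ are single orbits. The others are strips between two orbits. The width of such a strip tends to zero as $|t|\to\infty$, because its sections at the times $2\pi\Z$ project to disjoint arcs of the circle.

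\begin{lem}\label{three}
Assume {\rm(G1)} and {\rm(G2)}. If $\Min(\gamma)$ has an unbounded component, then it contains three continua $C_0,C_1,C_2$, with disjoint projections to $\T^2$, on none of which $\chi$ is constant.
\end{lem}

\begin{proof}
By the boundary bumping lemma, $\Min(\gamma)$ contains continua of arbitrarily large diameter through one point. Suppose that $\chi$ is constant on all of them. Then $\Min(\gamma)$ meets one level of $\chi$ at every time of a half-line. As the width of this level tends to zero, the projection of $\Min(\gamma)$ to $\T^2$ contains a limit set of an orbit. This contradicts (G1).

So $\chi$ is non-constant on some continuum $C\subset\Min(\gamma)$, and $C$ meets uncountably many levels that are single orbits. Choose three points of $C$ on such levels, distinct in $\T^2$. By boundary bumping again, each lies in an arbitrarily small non-degenerate subcontinuum of $C$. If $\chi$ were constant on one of these, it would be an arc of an orbit, which (G1) excludes.
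\end{proof}

Let $\mathcal Z$ be the set of tuples $(g,\gamma,C_0,C_1,C_2)$, where $g\in\mathcal O$, $\gamma\subset\{|y|\le4\}$ is any invariant graph for $g$, and the $C_i\subset\Min(\gamma)$ are non-empty continua. With the norm, the uniform distance and the Hausdorff distance, it is a separable metric space. Call a tuple \emph{exceptional} if $\gamma$ has irrational rotation number and the $C_i$ are as in Lemma \ref{three}.

\subsection{Comparison of nearby graphs}

\begin{lem}\label{key}
Every exceptional tuple has a neighborhood $\mathcal N\subset\mathcal Z$ for which there are $\eps>0$ and independent $g_1,g_2\in\mathcal X$ with the following property. If $(g,\gamma,C_i)$ and $(g',\gamma',C_i')$ lie in $\mathcal N$ and $g'=g+s_1g_1+s_2g_2$, then
\[
|c(\gamma')-c(\gamma)|\ge\eps|s|.
\]
\end{lem}

\begin{proof}
Mark the objects of the exceptional tuple with a star. The projected orbits of $\gamma^*$ solve $\dot x=v^*(t,x)$, where $v^*=h^*_Y(t,x,\gamma^*)$ is Lipschitz.

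\smallskip\noindent\emph{Step 1: all nearby curves meet the continua.}
There is $T\ge1$ with the following property. Let $v$ be continuous on $\T^2$ and close enough to $v^*$, and let $C$ be a continuum close enough to one of the $C_i^*$. Then every solution of $\dot x=v$, followed for the time $T$, meets the projection of $C$ to $\T^2$.

To see this, fix an initial point in $\T^2$. Since $\varrho$ is irrational, the point has a lift whose time precedes all times in $C_i^*$ and at which $\chi$ takes a value interior to the interval $\chi(C_i^*)$. Follow the solution of $\dot x=v^*$ from this lift beyond all times in $C_i^*$. Then $C_i^*$ has points strictly on both sides of it. By uniqueness of solutions for $v^*$, this persists under small changes of the initial point, of $v$ and of $C$. A connected set with points on both sides meets the curve. Compactness of $\T^2$ gives a uniform $T$.

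\smallskip\noindent\emph{Step 2: the two directions.}
For $i=1,2$ choose a smooth function $f_i$ such that $f_i\circ S^*$ equals $1$ on $\gamma^*$ above $C_i^*$, and $0$ above the other two continua. Put $\mathbf e_0=0$, and let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^2$. Given $\eps>0$, Proposition \ref{var}(b) provides directions $g_1,g_2$ and a vector $L^*\in\R^2$ such that, for all tuples in a small neighborhood $\mathcal N$,
\begin{equation}\label{dirs}
|\partial_sh|\le\eps,\qquad|L(z)-L^*+\mathbf e_i|\le\eps\quad(z\in\gamma,\ \pi z\in C_i).
\end{equation}
Here $L=(L_1,L_2)$ corresponds to $(g_1,g_2)$. For small $\eps$ these directions are independent, so $s$ is small when $\mathcal N$ is small. Below, the constants in $O(\cdot)$ do not depend on $\eps,g_1,g_2$, while those in $O_\eps(\cdot)$ may. We shrink $\mathcal N$ after fixing $\eps$, so that terms $O_\eps(|s|^2)$ are at most $\eps|s|$.

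Take two tuples as in the statement, and suppose that $|c'-c|\le\eps|s|$. We must show that $s=0$.

\smallskip\noindent\emph{Step 3: a maximum principle.}
Write $u'-u=(c'-c)x-(a'-a)t+w$, with $w$ periodic. Let $v$ be the mean of $h_Y$ between $\gamma$ and $\gamma'$. Subtracting the two equations \eqref{HJ} and using \eqref{dirs}, we get
\[
\partial_tw+v\,\partial_xw=a'-a+O(\eps|s|).
\]
Evaluation at a minimum of $w$ gives $a'-a=O(\eps|s|)$. So the derivative of $w$ along solutions of $\dot x=v$ is $O(\eps|s|)$. Follow a solution that starts at a minimum of $w$. By Step 1, for each $i$ we find $q\in C_i$ with
\begin{equation}\label{nearmin}
w(q)\le\min w+O(T\eps|s|).
\end{equation}
Since $\partial_xw$ is uniformly Lipschitz in $x$, we have $|\partial_xw|^2=O(w-\min w)$. As $\gamma'-\gamma=c'-c+\partial_xw$, it follows that
\begin{equation}\label{close}
|\gamma'(q)-\gamma(q)|^2=O(T\eps|s|).
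\end{equation}

\smallskip\noindent\emph{Step 4: variation of the splitting potential.}
Let $z\in\gamma$ lie above $q$, and put $\tilde q=\pi S(z)$. Let $z'\in\gamma'$ be the point with $\pi S'(z')=\tilde q$. All these points are in one slice. Since $\pi\circ S'$ is uniformly bi-Lipschitz on that slice of $\gamma'$, the vector $\Delta=z'-z$ is $O(|\gamma'(q)-\gamma(q)|)+O_\eps(|s|)$.

Write $\bar x=x\circ S$. On a slice, \eqref{exact} reads $dG=(Y\circ S)\,d\bar x-Y\,dx$. Taylor's formula gives the following identities, up to quadratic terms which are $O(T\eps|s|)$ by \eqref{close}:
\begin{align*}
0&=s\cdot\partial_s\bar x+d\bar x(\Delta),\\
G'(z')-G(z)&=s\cdot\partial_sG+Y(S(z))\,d\bar x(\Delta)-Y(z)\,dx(\Delta),\\
u'(\pi z')-u'(q)&=Y(z)\,dx(\Delta).
\end{align*}
Adding the last two and using the first, we obtain
\[
(\tilde u'-\tilde u)(\tilde q)=(u'-u)(q)+s\cdot L(z)+O(T\eps|s|).
\]
The points $q$ and $\tilde q$ have the same time and are a bounded distance apart. Therefore
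\[
(B'-B)(\tilde q)=w(q)-w(\tilde q)+s\cdot L(z)+O(T\eps|s|).
\]
Now $B(\tilde q)=\min B$, $B'(\tilde q)\ge\min B'$ and $w(\tilde q)\ge\min w$. With \eqref{dirs} and \eqref{nearmin}, this yields
\[
\min B'-\min B\le s\cdot(L^*-\mathbf e_i)+O(T\eps|s|)\qquad(i=0,1,2).
\]
Exchanging the two tuples gives
\[
\min B-\min B'\le-s\cdot(L^*-\mathbf e_j)+O(T\eps|s|)\qquad(j=0,1,2).
\]
The sum is $s\cdot(\mathbf e_i-\mathbf e_j)\le O(T\eps|s|)$ for all $i,j$, so $|s|=O(T\eps|s|)$. Since $T$ does not depend on $\eps$, a small enough $\eps$ forces $s=0$.
\end{proof}

\subsection{Proof of (G3)}
Take the neighborhood $\mathcal N$ of Lemma \ref{key} to be a small closed ball. Its projection to $\mathcal O$ is closed. Indeed, the graphs are uniformly Lipschitz, the continua are uniformly bounded, and $B$ depends continuously on $(g,\gamma)$. So a sequence of tuples whose parameters converge has a subsequence converging in $\mathcal N$.

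This projection has empty interior. Otherwise it would contain a square $\{g+s_1g_1+s_2g_2:0\le s_1,s_2\le s_0\}$. Choose a tuple of $\mathcal N$ above each point of a grid of mesh $s_0/n$. By Lemma \ref{key} we get $n^2$ values of $c$ at mutual distances at least $\eps s_0/n$. Since $c$ is bounded, this is impossible for large $n$.

As $\mathcal Z$ is separable, countably many such balls cover the exceptional tuples. The parameters of exceptional tuples therefore form a meagre set. By Lemma \ref{three}, every $g$ outside this set that satisfies (G1) and (G2) also satisfies (G3). This proves Proposition \ref{gen} and completes the proof of Theorem \ref{D}.\qed

\begin{thebibliography}{FPSS}

\bibitem[A61]{A61} V. I. Arnold, \emph{The stability of the equilibrium position of a Hamiltonian system of ordinary differential equations in the general elliptic case}, Soviet Math. Dokl. 2 (1961), 247--249.

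\bibitem[A64]{A64} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964), 581--585.

\bibitem[A94]{A94} V. I. Arnold, \emph{Mathematical problems in classical physics}, in Trends and Perspectives in Applied Mathematics, Springer, 1994, 1--20.

\bibitem[Ba]{Ba} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993), 279--283.

\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, \emph{Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. 217 (2016), 1--79.

\bibitem[CL]{CL} Q. Chen and R. de la Llave, \emph{Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems}, Nonlinearity 35 (2022); arXiv:2103.03847.

\bibitem[CY]{CY} C.-Q. Cheng and J. Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004), 457--517.

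\bibitem[DLS]{DLS} A. Delshams, R. de la Llave and T. M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. 217 (2008), 1096--1153.

\bibitem[DZ]{DZ} A. Delshams and K. Zhang, \emph{Generic global diffusion for analytic uncoupled a priori unstable systems}, arXiv:2412.11349.

\bibitem[Do]{Do} R. Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 1--46.

\bibitem[FF]{FF} G. Farr\'e and B. Fayad, \emph{Instabilities of invariant quasi-periodic tori}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Fa]{Fa} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. 36 (2023), 81--106.

\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina and T. M. Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.

\bibitem[Fe]{Fe} N. Fenichel, \emph{Asymptotic stability with rate conditions II}, Indiana Univ. Math. J. 26 (1977), 81--93.

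\bibitem[GT]{GT} V. Gelfreich and D. Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. 353 (2017), 507--547.

\bibitem[GLS]{GLS} M. Gidea, R. de la Llave and T. M. Seara, \emph{A general mechanism of diffusion in Hamiltonian systems: qualitative results}, Comm. Pure Appl. Math. 73 (2020), 150--209.

\bibitem[GM]{GM} M. Gidea and J.-P. Marco, \emph{Diffusion along chains of normally hyperbolic cylinders}, arXiv:1708.08314.

\bibitem[He]{He} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, vol. 1, Ast\'erisque 103--104 (1983).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KMV]{KMV} V. Kaloshin, J. N. Mather and E. Valdinoci, \emph{Instability of resonant totally elliptic points of symplectic maps in dimension 4}, Ast\'erisque 297 (2004), 79--116.

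\bibitem[LS]{LS} J. Leray and J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.

\bibitem[Moe]{Moe} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. 292 (2002), 163--171.

\bibitem[Mo]{Mo} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem[Or]{Or} R. Ortega, \emph{Asymmetric oscillators and twist mappings}, J. London Math. Soc. 53 (1996), 325--342.

\bibitem[Ze]{Ze} E. Zehnder, \emph{Homoclinic points near elliptic fixed points}, Comm. Pure Appl. Math. 26 (1973), 131--182.

\end{thebibliography}

\end{document}
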